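\documentclass[a4paper,oneside,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem*{thma}{Theorem A}
\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}[1]{\langle #1\rangle}

\title{Quasi-isometries of graphs of cyclic splittings of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the cyclic splitting graph of a free group $F_N$ of rank $N\ge 19$ is quasi-isometrically rigid: each of its quasi-isometries lies at bounded distance from a unique element of $\Out(F_N)$. The graphs of maximally-cyclic splittings and of very small splittings are rigid in the same sense.
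\end{abstract}

\section*{Introduction}

Much of what is known about the geometry of $\Out(F_N)$ comes from its actions on hyperbolic graphs, which play the part of the curve graph of a surface. Each of these graphs has several definitions that agree only up to quasi-isometry. One would therefore like to know whether the group can be recovered from their coarse geometry alone.

For surfaces the answer is known. Apart from a few small cases, automorphisms of the curve graph come from mapping classes (see \cite{Iva97}), and Rafi and Schleimer \cite{RS11} proved that the same holds for quasi-isometries, up to bounded error. They use connectedness of the Gromov boundary to lift a quasi-isometry of the curve graph to the mapping class group, and then appeal to the quasi-isometric rigidity of that group \cite{Ham05,BKMM12}.

For $\Out(F_N)$, counterparts of Ivanov's theorem were obtained by Bridson and Vogtmann for the spine of Outer space \cite{BV01}, by Aramayona and Souto for the free splitting graph \cite{AS11}, by Horbez and Wade for the graphs of cyclic splittings \cite{HW15}, and by Bestvina and Bridson for the free factor complex \cite{BB23}. Results of this kind underlie commensurator rigidity and measure equivalence rigidity \cite{HW20,GH21}, but they only concern exact symmetries. Here we prove the counterpart of the Rafi--Schleimer theorem for the graphs studied in \cite{HW15}.

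By a \emph{splitting} we mean a nontrivial minimal simplicial $F_N$-tree, up to equivariant homeomorphism. The vertices of $FZ_N$ are the splittings with cyclic or trivial edge stabilizers, and its edges join a splitting to its collapses. Requiring edge stabilizers to be closed under taking roots defines the subgraph $FZ_N^{max}$. Requiring in addition that tripod stabilizers be trivial defines $VS_N$, and requiring edge stabilizers to be trivial defines the free splitting graph $FS_N$. The \emph{quasi-isometry group} of a graph consists of its self-quasi-isometries up to bounded distance.

\begin{thma}
For $N\ge 19$, the action of $\Out(F_N)$ identifies it with the quasi-isometry group of each of the graphs $FZ_N$, $FZ_N^{max}$ and $VS_N$.
\end{thma}

The proof also covers $FS_N$, and shows that $FS_N$, $FZ_N^{max}$ and $FZ_N$ are pairwise non-quasi-isometric (Corollary~\ref{distinct}). The bound on $N$ comes from the theorem of Bestvina, Chaika and Hensel \cite{BCH21} that the boundary of the free factor graph is connected in rank at least $18$, which we use in ranks $N$ and $N-1$. Everything else works for $N\ge 9$. We do not settle the ranks $3\le N\le 18$.

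Our first step is modelled on \cite{RS11}, but its outcome is different. An arbitrarily complicated automorphism supported on a corank two free factor can be undone by a detour of bounded length near infinity (Section~\ref{s:detours}). So we lift a quasi-isometry not to $\Out(F_N)$, but to a graph $\D$ in which these automorphisms are bounded. This graph is hyperbolic relative to the links of the nonseparating one-edge free splittings, and we obtain a permutation of these splittings (Section~\ref{s:lift}). A link is a bundle over $FS_{N-1}$ whose fibers are products of two trees, and we show that its quasi-isometries preserve the fibers (Section~\ref{s:links}). This lets us repeat the argument in rank $N-1$. A dimension argument in the boundary then shows that the permutation preserves compatibility in a two-petal rose (Section~\ref{s:rose}), and a theorem of Horbez and Wade \cite{HW20} finishes the proof. No rigidity statement about quasi-isometries of $\Out(F_N)$ is used.

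\section{Free splittings and their links}\label{s:background}

We write $F=F_N$ and $\Gamma=\Out(F)$, which acts on the left, and we assume that $N\ge 18$. The letter $X$ stands for any of $FS$, $FZ$, $FZ^{max}$, $VS$, and $FF$ is the free factor graph. For another free group $A$ we write $FS(A)$ and $FF(A)$. Rays and lines in hyperbolic graphs are uniform quasi-geodesics. The letter $M$ denotes a constant that may change from line to line.

\paragraph*{Hyperbolicity.}
All these graphs are hyperbolic. The natural maps $FS\to X\to FF$ are coarsely Lipschitz, coarsely onto, and \emph{preserve alignment}: they send geodesics to reparametrized quasi-geodesics \cite{HM13,BF14,KR14,Man14,Hor16}. (The graph $VS$ is quasi-isometric to $FZ^{max}$, as it contains all of its splittings with at most two edges.) For such a map, the boundary of the target is identified with a subspace of the boundary of the source \cite[Theorem 3.2]{DT17}. Thus $\partial FF\subseteq\partial X\subseteq\partial FS$.

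\begin{theo}[Bestvina--Chaika--Hensel \cite{BCH21}]\label{bch}
For $N\ge18$, the space $\partial FF$ is connected.
\end{theo}

\paragraph*{Projections in trees.}
The \emph{natural} vertices of a free splitting are those of valence at least $3$, and they cut it into natural edges. A \emph{collapse} is allowed to collapse any invariant set of edges of a subdivision. Refining a free splitting $T$ to a free action gives a map $\partial F\to T\cup\partial T$, which commutes with collapses and is injective on the preimage of $\partial T$. We use it to view points of $\partial F$ in $T\cup\partial T$.

If a free factor $A$ is not elliptic in $T$, we write $T_A$ for its minimal subtree. Medians, projections to $T_A$ and projections to axes commute with collapses whenever they are defined. For $v$ hyperbolic in $T$, let $\tw_v(\xi,\eta;T)\in\mathbb Z$ be the signed number of periods of $v$ between the projections of $\xi$ and $\eta$ to the axis of $v$ (compare \cite{CP12}). It changes by at most $1$ under a collapse in which $v$ stays hyperbolic. An element is \emph{nonsimple} if it lies in no proper free factor; it is then hyperbolic in every free splitting.

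\paragraph*{Pointed splittings.}
Let $A$ be a free group of rank at least $3$. The vertices of the graph $E_k(A)$ are the tuples $(T,p_1,\dots,p_k)$, where $T$ is a free splitting of $A$ and the $p_i$ are points of $T$, up to equivariant homeomorphism. Edges are given by collapses that respect the marked points. The group $A^k\rtimes\Aut(A)$ acts cocompactly. We put $E(A)=E_1(A)$ and $L(A)=E_2(A)$, and denote by $b$ the forgetful maps to $FS(A)$.

The median of three distinct points of $\partial A$ defines a $1$-Lipschitz section $FS(A)\to E(A)$, which we call \emph{standard}. Every pair $(T,p)$ with $p$ natural lies on a standard section.

\begin{lemma}\label{median}
The map $E_k(A)\to E(A)^k$ is a quasi-isometric embedding. In particular, the median of three points in a common fiber of $E(A)$ is a coarsely Lipschitz function of these points.
\end{lemma}

\begin{proof}
Consider two vertices of $E_k(A)$, over $T$ and $T'$. After a collapse, all marked points are natural. Move the first point to its target along a geodesic of $E(A)$, while the others follow standard sections. Return to $T$ along the same path of $FS(A)$, with all points following standard sections. Treat the other points in turn, and finish over $T'$.
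\end{proof}

\paragraph*{Links.}
Let $\Sp$ be the set of nonseparating one-edge free splittings of $F$. The vertex group $A_s$ of $s\in\Sp$ is a corank one free factor, whose conjugacy class determines $s$. Apart from $s$, the only free splittings in which $A_s$ is elliptic are the splittings $A_s\ast\g t$ and their common refinements with $s$.

Let $\D\subseteq FS$ be the subgraph spanned by the splittings in which no $A_s$ is elliptic. The \emph{link} $L_s\subseteq\D$ is spanned by the refinements of $s$. The subgraph $\widehat\D$ spanned by $\D\cup\Sp$ is obtained from $\D$ by coning off the links. Its inclusion in $FS$ is a quasi-isometry, since every refinement of $A_s\ast\g t$ is compatible with $s$.

Write $F=A\ast\g t$ with $A=A_s$, and fix $\eta\in\partial A$. Following \cite{HM13b}, for $T$ in which $A$ is not elliptic we let
\[
\pi_s(T)=(T_A,p^+,p^-)\in L(A),
\]
where $p^\pm$ is the projection of $t^{\pm1}\eta$ to $T_A$. This map sends edges to edges or vertices. Its restriction to $L_s$ is a quasi-isometry, whose inverse blows up the vertex of $s$ and attaches the edge at $p^+$ and $p^-$. Hence:
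\begin{itemize}
\item[$(\star)$] If two vertices of $L_s$ are joined by a path of length $m$ in $\widehat\D\smallsetminus\{s\}$, their distance in $L_s$ is at most $m+2$.
\end{itemize}

We fix a decomposition $F=B\ast\g{x,y}$, and let $\sigma\in\D$ be the two-petal rose with vertex group $B$ and petals $x$ and $y$.

\begin{lemma}\label{generation}
The graph $\D$ is connected. The map $\gamma\mapsto\gamma\sigma$ is a quasi-isometry from $\Gamma$ to $\D$, for the word metric given by a finite generating set together with $\Stab(\sigma)$.
\end{lemma}

\begin{proof}
The action is cocompact, every vertex is a collapse of a free action, and the free actions span the spine of Outer space, which is connected. Two free actions refining the same $T\in\D$ are related by changing the blow-up at one vertex of $T/F$ at a time. Each change takes place in a connected subgraph of rank at most $N-2$, so the splittings before and after it collapse to a common two-petal rose. Thus a path of length $m$ in $\D$ yields a word of length at most $Mm+M$.
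\end{proof}

Let $Y$ be obtained from $\D$ by attaching a combinatorial horoball \cite{GM08} to each link. Crushing the part $H_s$ of positive depth in each horoball to $s$ gives a map $Y\to\widehat\D$. A bound on the distance in $Y$ between two vertices of $\D$ gives a bound on their distance in $\D$.

\begin{prop}\label{relhyp}
The graph $Y$ is hyperbolic, and $Y\to FS$ preserves alignment. Distinct links have bounded coarse intersection in $\D$. Every quasi-isometrically embedded plane in $\D$ lies in a neighborhood of a link, whose radius depends only on the constants of the embedding.
\end{prop}

\begin{proof}
Let $c$ be a $1$-cycle of length $m$ in $Y$. As $\widehat\D$ is hyperbolic, the image of $c$ is a sum of at most $Mm$ embedded cycles of bounded length. By $(\star)$, each of these lifts to a cycle of bounded length in $Y$. Subtracting the lifts from $c$ leaves a cycle of length at most $Mm$, supported in the disjoint and uniformly hyperbolic graphs $H_s$. So filling all short cycles of $Y$ gives a complex with a linear homological isoperimetric inequality. It is simply connected, as is seen by crushing the filled $H_s$. Hence $Y$ is hyperbolic \cite[Section 2]{GM08}.

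Horoballs are uniformly quasiconvex, so alignment is preserved by \cite[Proposition 2.5]{KR14}. By \cite[Theorem 1.1]{Sis12}, hyperbolicity of $Y$ implies that $\D$ is asymptotically tree-graded with respect to the links. The last two assertions hold in all such spaces \cite[Theorem 4.1 and Proposition 5.4]{DS05}.
\end{proof}

\section{Detours at infinity}\label{s:detours}

An \emph{$r$-chain at $z\in X$} is a finite sequence in $\partial X$ whose consecutive terms have Gromov product at least $r$ at $z$. Consider a family of pairs $(\Xi,z)$, with $\Xi\subseteq\partial X$ finite. We say that it is \emph{uniformly tight} if for every $r$ there is $K$ such that, for every pair in the family, any two points of $\Xi$ are joined by an $r$-chain at $z$ with at most $K$ terms. This property is preserved by quasi-isometries, and by moving the points $z$ a bounded distance.

Fix a set $\Xi_0$ of three points of $\partial FF$. This section is devoted to the following statement.

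\begin{prop}\label{tight}
For every $m$, the pairs $(\gamma\Xi_0\cup\gamma'\Xi_0,\gamma\sigma)$ with $d_\D(\gamma\sigma,\gamma'\sigma)\le m$ are uniformly tight.
\end{prop}

For $u\in B$, let $\tau_u\in\Stab(\sigma)$ be the twist that fixes $B$ and $y$ and sends $x$ to $xu$. In a product $\gamma_1\cdots\gamma_k$, we call the factor $\gamma_i$ \emph{$r$-remote} if $\gamma_i\in\Stab(\sigma)$ and $d_X(\sigma,\gamma_1\cdots\gamma_i\sigma)\ge r$.

\begin{lemma}\label{remote}
For every $r$ there are an integer $k$ and a finite set $\Lambda\subseteq\Gamma$ such that every $\tau_u$ is a product of $k$ factors, each of which lies in $\Lambda$ or is $r$-remote.
\end{lemma}

\begin{proof}
It is enough to treat $X=FZ$. Let $A=B\ast\g y$, and let $s\in\Sp$ have vertex group $A$. By \cite{CM15}, there is $v\in A$ which is hyperbolic in every free or cyclic splitting of $A$. Fix $m$, let $n$ be large compared with $m$, and put $x'=v^nx$. Define automorphisms fixing $B$ pointwise by
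\[
g_1:(x,y)\mapsto(x',x'y),\qquad g_2:(x,y)\mapsto(y^{-1},x').
\]
The automorphism $t_u=g_1\tau_ug_1^{-1}$ sends $(x',y)$ to $(x'u,u^{-1}y)$, and $g_2\tau_{u^{-1}}g_2^{-1}$ sends $(x',y)$ to $(x',uy)$. Therefore
\[
\tau_u=g_1\,\tau_u\,g_1^{-1}\,g_2\,\tau_{u^{-1}}\,g_2^{-1}.
\]
Applying this identity $m$ times writes $\tau_u$ as a word in $g_1^{\pm1}$, $g_2^{\pm1}$ and $\tau_{u^{\pm1}}$, of length independent of $u$. The prefix before any letter $\tau_{u^{\pm1}}$ equals $h_1\cdots h_m$, for some $h_i\in\{g_1,t_ug_2,t_{u^{-1}}g_2\}$. Put $s_i=h_1\cdots h_is$ and $A_i=h_1\cdots h_i(A)$. It suffices to show that $d_{FZ}(s_0,s_m)\ge m-1$.

Since $t_u$ preserves both $A$ and $g_2(A)$, we have
\[
h_i(A)\in\{B\ast\g{v^nxy},\,B\ast\g{v^nx}\},\qquad h_i^{-1}(A)\in\{B\ast\g{x^{-1}y},\,B\ast\g x\}.
\]
In particular, $s_{i-1}$ and $s_i$ are the two collapses of a two-petal rose. The groups $A_{i-1}$ and $A_i$ share the noncyclic group $B$ and generate $F$, so they are never both elliptic in a cyclic splitting.

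\smallskip\noindent\emph{Claim.} For $0<i<m$, consider a path of length at most $3m$ in $FZ$ from a splitting in which $A_{i-1}$ is elliptic to $s_{i+1}$. Then $A_i$ is elliptic at some vertex of the path.

\smallskip
Translate by $(h_1\cdots h_i)^{-1}$. If the claim fails, $v$ is hyperbolic all along the path. For $c\in F$ not commuting with $v$, project to the axis of $v$ the attracting end of $c$, or a point fixed by $c$ if $c$ is elliptic. As edge stabilizers are cyclic, this gives a point of the axis, well defined up to two periods. So the number of periods between the points associated to two such elements $c,c'$ changes boundedly along each edge.

Fix $e\in B\smallsetminus\{1\}$ and let $c'=xex^{-1}$. Let $c=e$ if $h_i^{-1}(A)=B\ast\g x$, and $c=yey^{-1}$ otherwise. At the start of the path, $c$ and $c'$ have a common fixed point, so this number is bounded. The end of the path is the image of one of two fixed splittings under the automorphism $x\mapsto v^nx$, which fixes $v$ and $c$ and conjugates $c'$ by $v^n$. There the number has absolute value $n+O(1)$. This is impossible for large $n$, and the claim follows.

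\smallskip
The $s_i$ are pairwise distinct. Indeed, if $s_i=s_j$ with $j-i>0$ minimal, the path from $s_j$ back to $s_{i+2}$ contradicts the claim. Now take a path of length less than $m$ from $s_0$ to $s_m$. Suppose that $A_{i-1}$ is elliptic at one of its vertices, with $i<m$. Apply the claim to the rest of the path, followed by the path from $s_m$ back to $s_{i+1}$. We find that $A_i$ is elliptic at a strictly later vertex of the original path. So this path has length at least $m-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tight}]
Call $H\subseteq\Gamma$ \emph{tame} if $H\sigma$ is bounded in $X$ and the pairs $(\Xi_0\cup h\Xi_0,\sigma)$, for $h\in H$, are uniformly tight. Finite sets are tame by Theorem~\ref{bch}, and the product of two tame sets is tame. By Lemma~\ref{generation}, we only need to show that $\Stab(\sigma)$ is tame.

A subset $H\subseteq\Stab(\sigma)$ is tame provided that, for each $r$, its elements are products of boundedly many factors, each of which is $r$-remote or lies in a fixed tame set (depending on $r$). To see this, let $g$ and $g'$ be consecutive partial products. Both move $\sigma$ boundedly. If the factor between them lies in the tame set, then $g\Xi_0$ is joined to $g'\Xi_0$ by an $r$-chain of bounded length. If it is remote, then $g\sigma=g'\sigma$. At most one of the three rays from this vertex to $g\Xi_0$ follows a geodesic to $\sigma$ for a long time, and the same holds for $g'\Xi_0$. So some $\xi\in\Xi_0$ satisfies $(g\xi|g'\xi)_\sigma\ge r-M$, with $M$ independent of $r$. Concatenating gives the required chains.

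By Lemma~\ref{remote}, the set of all $\tau_u$ is therefore tame. Next let $\phi\in\Aut(B)$, extended by the identity on $x$ and $y$. Choose $g$ in the group generated by $\Aut(\g{x,y})$ and the $\tau_u$, with $d_X(\sigma,g\sigma)\ge r$; the element $g_1^m$ above will do. As $\phi$ commutes with $\Aut(\g{x,y})$ and conjugates $\tau_u$ to $\tau_{\phi(u)}$, the elements $\phi g\phi^{-1}$ form a tame set. In the product $\phi=(\phi g\phi^{-1})\cdot\phi\cdot g^{-1}$, the middle factor is $r$-remote. So $\Aut(B)$ is tame. Finally, $\Stab(\sigma)$ is the product of a finite set, $\Aut(B)$, and four conjugates of $\{\tau_u\}_{u\in B}$, one for each half-edge of the rose.
\end{proof}

\section{Coarse invariance of the free splitting graph}\label{s:lift}

In this section, \emph{frames} are the members $(\Xi,z)$ of a uniformly tight family in which each $\Xi$ contains two points $\xi_1,\xi_2$ with $(\xi_1|\xi_2)_z$ uniformly bounded. We view $\partial X$ inside $\partial Y$. A \emph{center} of the frame is a vertex of $\D$ which lies on a line of $Y$ joining two such points, and whose image in $X$ is uniformly close to $z$. Centers exist because $Y\to X$ preserves alignment and horoballs have bounded image. All bounds below depend only on the family. The pairs $(\gamma\Xi_0,\gamma\sigma)$ are frames, with centers near $\gamma\sigma$.

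\begin{lemma}\label{center}
Let $o$ be a center of a frame $(\Xi,z)$, and let $\xi\in\Xi$. If $w$ lies on a ray of $Y$ from $o$ to $\xi$ and $d_X(z,w)\le r$, then $d_Y(o,w)$ is bounded in terms of $r$. In particular, any two centers are at bounded distance in $\D$.
\end{lemma}

\begin{proof}
Consider the closest point projection to $[o,w]$ in $Y$. The point $\xi$ projects near $w$, and one of $\xi_1,\xi_2$ projects near $o$. Join these two points by an $R$-chain with at most $K$ terms, where $R$ is large compared with $r$. A line between consecutive terms has image outside the ball $B_X(z,R-M)$, whereas $[o,w]$ has image inside $B_X(z,r+M)$. So this line is far from $[o,w]$ in $Y$, and its projection has bounded diameter. Hence $d_Y(o,w)\le MK$. For the last assertion, every line between points of $\Xi$ lies near the union of two rays from $o$.
\end{proof}

\begin{lemma}\label{converse}
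Given frames $(\Xi,z)$, choose $\gamma$ with $\gamma\sigma$ uniformly close in $\D$ to a center. Then the pairs $(\Xi\cup\gamma\Xi_0,z)$ are uniformly tight.
\end{lemma}

\begin{proof}
Let $\xi\in\Xi$ and $r>0$. On a ray from the center to $\xi$, take a vertex of $\D$ whose distance to $z$ in $X$ is about $r$, and choose $\gamma'\sigma$ near it. By Lemma~\ref{center}, $d_\D(\gamma\sigma,\gamma'\sigma)$ is bounded in terms of $r$. Proposition~\ref{tight} joins the points of $\gamma\Xi_0\cup\gamma'\Xi_0$ by $r$-chains of bounded length. Some point of $\gamma'\Xi_0$ has Gromov product at least $r-M$ with $\xi$ at $z$.
\end{proof}

\begin{prop}\label{lift}
Let $X,X'$ be two of the graphs $FS$, $FZ$, $FZ^{max}$, $VS$, possibly equal, and let $q:X\to X'$ be a quasi-isometry. There is a quasi-isometry $\tilde q$ of $FS$, at bounded distance from $q$ in $X'$, with the following properties.
\begin{enumerate}
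\item It restricts to a quasi-isometry of $\D$, and to a permutation $s\mapsto\bar s$ of $\Sp$.
\item It sends $L_s$ within bounded Hausdorff distance of $L_{\bar s}$ in $\D$, and so induces a quasi-isometry $q_s:L(A_s)\to L(A_{\bar s})$.
\item If $A_s$ is not elliptic in $T$, the distance between $\pi_{\bar s}(\tilde qT)$ and $q_s(\pi_sT)$ is bounded in terms of $d_{FS}(s,T)$.
\end{enumerate}
All constants depend only on $N$ and those of $q$.
\end{prop}

\begin{proof}
Define $\tilde q(\gamma\sigma)$ to be a center of the frame $(q(\gamma\Xi_0),q(\gamma\sigma))$. If $\gamma\sigma$ and $\gamma'\sigma$ are close in $\D$, then by Proposition~\ref{tight} their images are centers of a common frame. By Lemma~\ref{center}, $\tilde q$ is thus a coarsely well defined, coarsely Lipschitz map of $\D$.

Let $q'$ be a quasi-inverse of $q$, and let $\gamma'\sigma$ be near $\tilde q(\gamma\sigma)$. By Lemma~\ref{converse}, the sets $q(\gamma\Xi_0)\cup\gamma'\Xi_0$ give frames. So do their images $\gamma\Xi_0\cup q'(\gamma'\Xi_0)$, and hence $\tilde q'(\gamma'\sigma)$ is near $\gamma\sigma$. By symmetry, $\tilde q$ is a quasi-isometry of $\D$.

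If $v_1,v_2\in A$ are nonsimple, the orbits of $\g{v_1}\times\g{v_2}$ in $L(A)$ are quasi-isometrically embedded planes, as one sees from the Lipschitz functions $\tw_{v_i}(\eta,p_i;T)$. By cocompactness, every vertex lies on such a plane with uniform constants. Planes for $(v_1,v_2)$ and for $(v_1',v_2')$ both have unbounded coarse intersection with any plane for $(v_1,v_2')$. By Proposition~\ref{relhyp}, the planes of $L_s$ are therefore all sent near the same link $L_{\bar s}$, and $\tilde q(L_s)$ lies in a uniform neighborhood of it. Arguing likewise with $q'$, we find that $s\mapsto\bar s$ is a permutation and that (2) holds.

So $\tilde q$ extends to a quasi-isometry of $\widehat\D$, and hence of $FS$. It turns a path of $\widehat\D$ avoiding $s$ into a path of comparable length avoiding $\bar s$. Applying this to a shortest path from $T$ to $L_s$ gives (3).
\end{proof}

\section{Quasi-isometries of links}\label{s:links}

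Let $A$ be free with basis $a_1,\dots,a_n$, where $n\ge3$, and let $T_0$ be its Cayley tree. We write $E=E(A)$ and $L=L(A)$. Our aim is the following.

\begin{prop}\label{fibered}
For every quasi-isometry $q$ of $L$, there is a quasi-isometry $\psi$ of $FS(A)$ such that $b\circ q$ is at bounded distance from $\psi\circ b$. In particular, $q$ sends each fiber within bounded Hausdorff distance of a fiber. All constants depend only on $n$ and those of $q$.
\end{prop}

\subsection{Flaring.}

A map between free splittings is \emph{foldable} if it is equivariant, injective on natural edges, and has at least two gates at each vertex. We use three results of Handel and Mosher; the first two are in \cite[Section 4]{HM14}.
\begin{itemize}
\item A foldable map is a composition of folds, each moving at most $2$ in $FS(A)$, such that all partial compositions are foldable.
\item \emph{Combing.} Let $T'\to T$ collapse a forest. A foldable map $S'\to T'$ descends to a foldable map $S\to T$, by collapsing the preimage of the forest. Conversely, every foldable map $S\to T$ arises in this way, with $S'$ the minimal subtree of the fiber product $S\times_TT'$.
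\item \emph{The Two Over All Theorem} \cite{HM22}. There is $\Delta$ such that if $S\to T$ is foldable and $d(S,T)\ge3\Delta$, then the image of some natural edge of $S$ crosses four natural edges of $T$ in every orbit.
\end{itemize}
Handel and Mosher point out that the last theorem can be thought of as a flaring property of pointed splittings. The next two lemmas give the version we need.

\begin{lemma}\label{generators}
If every $a_i$ moves $(T,p)\in E$ by at most $R$, then $d(T_0,T)\le MR+M$.
\end{lemma}

\begin{proof}
Let $I$ be a segment of a free splitting $T$. Consider the foldable maps $S\to T$ that inject into $I$ some segment $J$ whose interior contains a natural edge of $S$ from each orbit. The \emph{depth} of $I$ is the supremum of $d(S,T)$ over these maps, and is $0$ if there is none. Factoring a map through a splitting at distance about $3\Delta$ from its source, we get:
\begin{itemize}
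\item[$(\dagger)$] If $S\to T$ is foldable and $d(S,T)\ge3\Delta$, the image of some natural edge of $S$ surjects to $T/A$ and has depth at least $d(S,T)-M$.
\end{itemize}

We claim that if a collapse $T'\to T$ maps a segment $I'$ onto $I$, then their depths differ by at most $M$. First let $J'\subseteq S'$ witness a large depth for $I'$, and comb. The image of $J'$ in $S$ injects into $I$. It contains a natural edge from each orbit, including that given by $(\dagger)$. This proves one inequality.

Conversely, let $J\subseteq S$ witness a large depth for $I$, and let $J'$ be its shortest lift to $S'$. Then $J'$ injects into $I'$, because $S'$ lies in the fiber product. It contains a translate of every natural edge of $S'$ which is not collapsed to a point in $S$. The edge given by $(\dagger)$ is not collapsed, since it surjects to $T'/A$. The claim follows.

We may assume that $(T,p)$ lies on a standard section $\Sigma$. Along a path $(T_j,p_j)$ from $(T,p)$ to $(T,a_ip)$, the segments $[\Sigma(T_j),p_j]$ correspond under the collapses. So $[p,a_ip]$ has depth at most $MR+M$. Map $T_0$ to $T$ by sending $1$ to $p$, and collapse the edges with degenerate image. As long as there is only one gate, slide $p$ in its direction; this shrinks all segments $[p,a_ip]$. We end with a foldable map from $T_0$ or a collapse of it, whose natural edges have images of depth at most $MR+M$. Now apply $(\dagger)$.
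\end{proof}

\begin{lemma}\label{flaring}
There are a nonsimple $v\in A$ and a standard section $\Sigma$ such that, for every $T$, the point $\Sigma(T)$ lies on the axis of $v$ and
\[
d(T_0,T)\le M\,d_E(\Sigma(T),v\Sigma(T))+M.
\]
\end{lemma}

\begin{proof}
Let $W$ be a reduced word that begins and ends with $a_1$ and contains all reduced words of length two. Consider a segment of $T_0$ labelled $W$, and let $\Omega^-,\Omega^+\subseteq\partial A$ be the sets of ends beyond its first and last edges. We claim that every free splitting $T$ has a point that lies between any point of $\Omega^-$ and any point of $\Omega^+$.

We may assume that the action on $T$ is free. If the claim fails, the convex hulls of $\Omega^-$ and $\Omega^+$ share an edge $e$. Viewed as a partition of $\partial A$, this edge crosses every edge of the segment. The edges of $T_0$ that $e$ crosses form a finite subtree. At a leaf of this subtree there are two directions whose sets of ends lie on opposite sides of $e$. A translate of our segment takes the turn formed by these directions. The corresponding translate of $e$ then crosses $e$, which is absurd.

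Let $h_0=WW$ and $h_i=Wa_iW$. These elements generate $A$. Put $v=h_0\cdots h_n$, which is nonsimple by Whitehead's lemma. Let $\Sigma$ be the median of $v^{-\infty}$, $v^{+\infty}$ and $\eta=a_2^{+\infty}$, and let $g_j=h_0\cdots h_{j-1}$ for $0\le j\le n+1$. In $T_0$, the $g_j^{-1}$-translate of the axis of $v$ reads $W$ just before and just after the vertex $1$. In $T$, the projection of $\eta$ to this translate is thus the median of $\eta$ and the two points given by the claim. It does not depend on $j$, so it equals $\Sigma(T)$. Hence the points $g_j\Sigma(T)$ lie on the axis of $v$. By the claim again, they appear there in weakly increasing order.

Take a path of length $R$ in $E$ from $\Sigma(T)$ to $v\Sigma(T)$. Its fiberwise median with $g_j\Sigma$ and $g_{j+1}\Sigma$ joins $g_j\Sigma(T)$ to $g_{j+1}\Sigma(T)$. So each $h_j$ moves $\Sigma(T)$ by at most $R$, and Lemma~\ref{generators} applies.
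\end{proof}

\subsection{Asymptotic cones.}

By cocompactness, we may base all asymptotic cones of $E$ at $x_0=\Sigma(T_0)$, and those of $L$ at $(x_0,x_0)$. A cone $E_\omega$ maps by $b$ to an $\R$-tree, the cone of $FS(A)$. By Lemma~\ref{median}, $L_\omega$ is bi-Lipschitz to
\[
\{(x_1,x_2)\in E_\omega\times E_\omega: b(x_1)=b(x_2)\},
\]
and the fibers of $E_\omega$ carry a Lipschitz median $\mu$. A \emph{cut line} is a bi-Lipschitz line $\ell$ in a fiber of $E_\omega$, together with a Lipschitz function $f:E_\omega\to\R$ that satisfies $f(\ell(t))=t$ and is locally constant outside $\ell$.

\begin{lemma}\label{cone}
The fibers of $E_\omega$ contain no simple closed curve. Every point of $E_\omega$ is the only intersection point of two cut lines.
\end{lemma}

\begin{proof}
Let $P$ be the projection to a subtree of a tree. If $P(y)\neq P(y')$, then $P(y)=\mu(y,y',P(y))$, while $y=\mu(y,y,P(y))$. So for a limit $P$ of fiberwise projections, and $y,y'$ in one fiber of $E_\omega$,
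\begin{equation}\label{gate}
P(y)\ne P(y')\quad\Longrightarrow\quad d(y,P(y))\le M\,d(y,y').
\end{equation}
In particular, the retraction $\mu(a,c,\cdot)$ of a fiber is locally constant outside its image. Every arc from $a$ to $c$ in the fiber therefore lies in this image. Three points on a simple closed curve would all be equal to their median, so there is no such curve.

Now let $P$ be the fiberwise projection to the axis of $v$ (a Lipschitz retraction, as in \cite{Mit98}). Let $f$ count the periods from $\Sigma$ to $P$, and let $\ell$ be the limit of the orbit $\g vx_0$. Suppose that $f$ varies by at least $3$ along a path of length $R$ in $E$ starting over $T$. Take its median with suitable sections $v^k\Sigma$ and $v^{k+1}\Sigma$, and return to $T$ along a section. This gives $d_E(\Sigma(T),v\Sigma(T))\le2R$. By Lemma~\ref{flaring}, the limit of $f$ is thus locally constant outside the fiber of $x_0$. Consequently it is constant on every limit of standard sections.

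By Lemma~\ref{median}, a point on the axis of $v$ in $T$ is within $Md(T_0,T)+M$ of $\g vx_0$. So if $x$ is in the fiber of $x_0$ but not on $\ell$, then $P(x)\ne x$. Choose a limit of standard sections through $x$. For $y$ near $x$, let $y'$ be the point of this section in the fiber of $y$. By \eqref{gate} we have $P(y)=P(y')$, so $f(y)=f(y')=f(x)$. Thus $\ell$ is a cut line. If $g\in A$ does not commute with $v$, then $f$ vanishes on $g\ell$, so $\ell\cap g\ell=\{x_0\}$. We conclude by homogeneity.
\end{proof}

We shall \emph{blow up} a cone at a point, that is, take an ultralimit of its dilations. The result is again an asymptotic cone, and cut lines through the point converge to cut lines. By Kirchheim's theorem \cite{Kir94}, the blow-up of a Lipschitz map from $\R^k$ at almost any point pulls the metric back to a seminorm. The map is constant if this seminorm vanishes almost everywhere.

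\begin{lemma}\label{noflat}
If $(\ell,f)$ is a cut line, the function $(x_1,x_2)\mapsto f(x_1)$ is constant on every bi-Lipschitz copy of $\R^3$ in $L_\omega$.
\end{lemma}

\begin{proof}
Otherwise, after blowing up, we may assume that it is linear and nonzero on $\R^3$. Then $x_1\in\ell$ everywhere on $\R^3$, and $x_2$ stays in the fiber of $\ell$. By Lemma~\ref{cone}, the image of a closed ball in this fiber is a dendrite, of dimension at most $1$. So a $3$-ball embeds in a space of dimension at most $2$, a contradiction.
\end{proof}

\begin{lemma}\label{conefibers}
Every bi-Lipschitz homeomorphism $\Theta$ between asymptotic cones of $L$ sends fibers to fibers.
\end{lemma}

\begin{proof}
\emph{Step 1: $b\Theta$ is constant along Lipschitz paths in fibers.}
Let $(\ell,f)$ be a cut line, let $\gamma$ be a unit speed path in its fiber, and write $\Theta(\ell(t),\gamma(u))=(\alpha(t,u),\beta(t,u))$. Suppose that $b\alpha$ is not constant. After blowing up, $\gamma$ is a geodesic line, and $\alpha$, $\beta$, $b\alpha$ pull the metrics back to seminorms on $\R^2$, the last one nonzero. As $b\alpha$ takes values in a tree, its seminorm has a one-dimensional kernel $\R w$.

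We claim that the $t$-coordinate of $w$ is zero. Otherwise the function $G$, given by $f$ on the first coordinate of $\Theta^{-1}$, grows linearly along $(\alpha,\beta)(\R w)$. If neither $\alpha$ nor $\beta$ is constant on $\R w$, both are bi-Lipschitz. Then
\[
\{(\alpha(z),\beta(z')):z-z'\in\R w\}
\]
is a bi-Lipschitz copy of $\R^3$ on which $G$ is not constant. If $\beta$, say, is constant on $\R w$, use instead $\{(\alpha(z),\alpha(z')):z-z'\in\R w\}$. It contains the line $\alpha(\R w)\times\{\alpha(0)\}$, which stays at bounded distance from $(\alpha,\beta)(\R w)$, so again $G$ is not constant on it. Both cases contradict Lemma~\ref{noflat}, and the claim follows.

If $\gamma$ is also a cut line, the $u$-coordinate of $w$ vanishes by symmetry, which is absurd. So $b\Theta$ is constant on products of two cut lines, and hence on every $\ell\times\{y\}$. For general $\gamma$, the map $b\alpha$ is therefore independent of $t$, and the claim forces it to be constant. Since the two coordinates play the same role, Step 1 follows.

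\smallskip\noindent\emph{Step 2.}
Let $(x_1,x_2)\in L_\omega$. Let $V_i$ be the set of points joined to $x_i$ by a Lipschitz path in its fiber, with the length metric. By Lemma~\ref{cone}, $V_i$ is a geodesically complete $\R$-tree that branches everywhere. By Step 1 for $\Theta^{\pm1}$, the map $\Theta$ restricts to a homeomorphism from $V_1\times V_2$ to a product of the same kind. Such a homeomorphism is a product map, up to exchanging the factors \cite[Theorem 5.1]{KKL98}. So there is a line $\delta\subseteq V_1$ such that $\Theta(\delta\times\{x_2\})$ runs along a cut line $(\ell',f')$ in one coordinate.

Let $x_2'$ be any point in the fiber of $x_2$. The line $\Theta(\delta\times\{x_2'\})$ lies in a single fiber, at bounded distance from the previous line. So $f'$ is unbounded on it, and it must lie over $b(\ell')$. Thus $b\Theta(x_1,x_2')=b\Theta(x_1,x_2)$. The first coordinate is treated in the same way.
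\end{proof}

\begin{proof}[Proof of Proposition \ref{fibered}]
We adapt an argument from \cite{KKL98}. For a pair $\Sigma$ of standard sections, let $\psi_\Sigma=b\circ q\circ\Sigma$. These maps are uniform quasi-isometric embeddings of $FS(A)$: otherwise, a limit of $q$ would send points of distinct fibers to one fiber, contradicting Lemma~\ref{conefibers} for its inverse.

For two pairs $\Sigma,\Sigma'$, the distance between $\Sigma(T)$ and $\Sigma'(T)$ grows at most linearly in $d(T_0,T)$. By Lemma~\ref{conefibers}, the distance between $\psi_\Sigma(T)$ and $\psi_{\Sigma'}(T)$ grows sublinearly. So all the $\psi_\Sigma$ have the same boundary map. Every vertex of $FS(A)$ is uniformly close to the center of an ideal triangle, so the $\psi_\Sigma$ are uniformly close to a single map $\psi$. As the pairs $\Sigma$ coarsely cover $L$, the maps $bq$ and $\psi b$ are close, and $\psi$ is coarsely onto.
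\end{proof}

\section{Invariance of rose-compatibility}\label{s:rose}

From now on $N\ge19$. Two elements of $\Sp$ are \emph{rose-compatible} if they are the two collapses of a two-petal rose.

\begin{theo}[Horbez--Wade {\cite[Section 3]{HW20}}]\label{hw}
For $N\ge3$, every automorphism of the rose-compatibility graph on $\Sp$ is induced by a unique element of $\Out(F_N)$.
\end{theo}

Let $\tilde q$ be as in Proposition~\ref{lift}, and let $s,s'$ be rose-compatible. We will show that $\bar s$ and $\bar s'$ are rose-compatible. We may assume that $s$ and $s'$ are the collapses of $\sigma$, with vertex groups $A=B\ast\g y$ and $A'=B\ast\g x$. Let $\bar A$ and $\bar A'$ be the vertex groups of $\bar s$ and $\bar s'$.

By Proposition~\ref{fibered}, $q_s$ covers a quasi-isometry $\psi:FS(A)\to FS(\bar A)$. Since $N-1\ge18$, we may apply Proposition~\ref{lift} to $\psi$, and assume that $\psi=\tilde\psi$. Then $\psi$ sends the nonseparating splitting $s_B$ of $A$ with vertex group $B$ to a nonseparating splitting $s_C$ of $\bar A$, whose vertex group $C$ has corank two in $F$. It induces a quasi-isometry $L(B)\to L(C)$, which covers a quasi-isometry $\chi:FS(B)\to FS(C)$. Starting from $s'$, we define $\psi'$, $s'_B$, $C'$ and $\chi'$ in the same way. To compare the two constructions, we need paths from $L_{\bar s}$ to $L_{\bar s'}$ along which $C$ is not elliptic.

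\subsection{A dimension argument.}

Let $Z$ be the simplicial complex whose $k$-simplices are the $(k+1)$-edge free splittings in which $C$ is elliptic. We measure distances in $FS$.

\begin{lemma}\label{small}
The complex $Z$ has dimension at most $4$ and is uniformly quasiconvex. A subset of $Z$ of diameter $R$ can be contracted inside a subset of $Z$ whose diameter is bounded in terms of $R$.
\end{lemma}

\begin{proof}
A splitting in $Z$ refines to a graph of rank two in which all vertices, except that of $C$, have trivial group and valence at least $3$. Such a graph has at most five edges.

View free splittings as sphere systems. Hatcher's flow \cite{Hat95} contracts the sphere complex to a given sphere by surgeries along it, and surgery paths are uniform reparametrized quasi-geodesics \cite{HH17}. So it suffices to see that surgery along a sphere of $Z$ preserves $Z$. The group $C$ is elliptic exactly when $\partial C$ lies on one side of every lifted sphere. This condition is preserved, because one side of a surgered sphere is an intersection of sides of the spheres from which it is built.
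\end{proof}

\begin{lemma}\label{cube}
For every $D$, there are an embedded $6$-cube $Q\subseteq\partial FS$, nonempty open sets $O,O'\subseteq Q$, and vertices $U\in L_s$ and $U'\in L_{s'}$ with the following properties. We have $d(U_A,s_B)\ge D$, and every point of $O$ is the end of a ray in $\widehat\D$ which starts with $s,U$ and never returns to $s$. The same holds for $s'$, $U'$ and $O'$. The constants of the rays do not depend on $D$.
\end{lemma}

\begin{proof}
Identify $F$ with the fundamental group of a sphere with $N+1$ punctures, so that $s$ and $s'$ are dual to disjoint arcs. Trees dual to ending laminations are indecomposable, and so define points of $\partial FZ$. These points depend continuously on the lamination, and determine it \cite[Theorem 0.1 and Section 5]{Hor16}. So the space $\mathcal{EL}$ of ending laminations injects continuously into $\partial FS$.

Take a ray from $s$ to a point of $\mathcal{EL}$ that does not return to $s$. A pseudo-Anosov homeomorphism of the complement of the first arc fixes $s$. It has unbounded orbits in $FS(A)$, by the same result of \cite{Hor16}. Applying a large power of it to the ray gives $U$, and an open subset of $\mathcal{EL}$ with the required property. We do the same for $s'$.

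By Gabai's theorem \cite{Gab14}, $\mathcal{EL}$ is homeomorphic to the set of points of $\R^{2k+1}$ with at most $k$ rational coordinates, where $k=N-3\ge6$. This is the complement of countably many affine subspaces of dimension $k$. It therefore contains a generic affine $6$-cube meeting both open sets.
\end{proof}

Fix $D$ large compared with the constants of $\tilde q$, and a nonprincipal ultrafilter $\omega$. Limits, bounds and the phrase ``almost every $n$'' now refer to $\omega$. Two sequences of free splittings are \emph{$C$-linked} if they are joined by paths of bounded length along which $C$ is not elliptic.

Let $(h_n)$ be a sequence in $\Gamma$ fixing $s$ and $s'$. Choose $U_n\in L_{\bar s}$ near $\tilde q(h_nU)$ and $U_n'\in L_{\bar s'}$ near $\tilde q(h_nU')$. Then $(U_n)_{\bar A}$ is uniformly close to $\psi(h_nU_A)$, and so is far from $s_C$. The sequence $h_nU_A$ is bounded in $FS(A)$. By Proposition~\ref{lift}(3) in rank $N-1$, we get:
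\begin{itemize}
\item[$(\ddagger)$] The projection of $(U_n)_{\bar A}$ to $L(C)$ stays at bounded distance from the image of the projection of $h_nU_A$ to $L(B)$. The same holds for $U_n'$ and $L(C')$.
\end{itemize}

\begin{lemma}\label{linked}
There is a sequence that is $C$-linked to $(U_n)$ and $C'$-linked to $(U_n')$.
\end{lemma}

\begin{proof}
Let $\iota_n:Q\to\partial FS$ be the boundary map of $\tilde qh_n$. Uniformly in $n$, two points of $Q$ are close if and only if their images have large Gromov product at $\bar s$. Let $W\subseteq Q$ be the closed set of those $\xi$ for which $\sup_{z\in Z}(\iota_n\xi|z)_{\bar s}$ tends to infinity.

We claim that $\dim W\le4$. Let $R$ be large. Take a finite open cover of $W$ of multiplicity at most $7$, so fine that points in intersecting sets have images with Gromov product at least $R$ for all $n$. Pick a point $\xi_i$ in each set. Since $Z$ is quasiconvex and contains $\bar s$, for almost every $n$ there are vertices $z_i\in Z$ near the points at distance $R$ on the rays from $\bar s$ to $\iota_n\xi_i$. Fix such an $n$. Intersecting sets give uniformly close vertices. By Lemma~\ref{small}, the assignment $i\mapsto z_i$ extends to a continuous map from the nerve to $Z$, under which simplices have images of diameter bounded independently of $R$. We obtain a map $W\to Z$ such that two points in one fiber satisfy $(\iota_n\xi|\iota_n\xi')_{\bar s}\ge R-M$. So $W$ maps with arbitrarily small fibers to complexes of dimension at most $4$, which proves the claim.

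A closed set of dimension at most $4$ is nowhere dense in a $6$-cube and does not disconnect it \cite[Chapter IV]{HuW41}. Define $W'$ in the same way from $C'$. Choose $\zeta\in Q\smallsetminus(W\cup W')$, a point $\xi\in O\smallsetminus W$, and a path from $\xi$ to $\zeta$ in $Q\smallsetminus W$. By compactness, there is $R_0$ such that for almost every $n$, the $\iota_n$-image of this path has Gromov products at most $R_0$ with $Z$. For $R$ large, follow the ray from $U$ towards $\xi$ up to distance $R$ from $s$. Then shadow the path from $\xi$ to $\zeta$ at distance $R$, ending at the vertex $V$ at distance $R$ on a fixed ray from $\sigma$ to $\zeta$. The images under $\tilde qh_n$ give paths of bounded length from $U_n$ to $\tilde q(h_nV)$, and their second parts avoid $Z$ by the choice of $R$.

The first part lies on a uniform quasi-geodesic issuing from $\bar s$ and not returning to it. If it met $Z$, it would stay near $Z$ until then, by quasiconvexity. So $U_n$ would be joined to $Z$ by a path along which $\bar A$ is not elliptic, of length bounded independently of $D$. Restricting this path to $\bar A$ would bound the distance from $(U_n)_{\bar A}$ to $s_C$, contradicting the choice of $D$. Thus $\tilde q(h_nV)$ is $C$-linked to $(U_n)$. By symmetry, for $R$ large it is also $C'$-linked to $(U_n')$.
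\end{proof}

\subsection{End of the proof.}

\begin{lemma}\label{same}
The free factors $C$ and $C'$ are conjugate.
\end{lemma}

\begin{proof}
Suppose not. They have the same rank, which exceeds $N/2$, so they are neither nested nor disjoint. By the Behrstock inequality for subfactor projections \cite{BF14b}, in the form proved by Taylor \cite{Tay14}, no sequence of free splittings has restrictions that go to infinity in both $FF(C)$ and $FF(C')$.

For each $R$, every large enough ball of $FS(B)$ contains a vertex whose $\chi$-image is $R$-far from a base point in $FF(C)$, because $\Out(C)$ acts cocompactly and $FF(C)$ is unbounded. The same holds for $\chi'$. Choose a vertex whose $\chi$-image is very far, and move it boundedly to make its $\chi'$-image far as well. In this way we find $h_n\in\Aut(B)$ such that $\chi(h_nU_B)$ goes to infinity in $FF(C)$ and $\chi'(h_nU'_B)$ goes to infinity in $FF(C')$. By $(\ddagger)$, so do $(U_n)_C$ and $(U'_n)_{C'}$. The sequence given by Lemma~\ref{linked} yields a contradiction.
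\end{proof}

\begin{prop}\label{rose}
The splittings $\bar s$ and $\bar s'$ are rose-compatible.
\end{prop}

\begin{proof}
After conjugating, we have $C=C'$. Write $F=\bar A\ast\g t$ and $\bar A'=C\ast\g w$, and let
\[
w=a_0t^{\epsilon_1}a_1\cdots t^{\epsilon_k}a_k,\qquad a_i\in\bar A,\quad\epsilon_i=\pm1,
\]
be reduced. We have $k\ge1$, as $\bar s\neq\bar s'$. It suffices to find $w'\in\bar A'\cap\bar At^{\pm1}\bar A$. Indeed, then $F=\bar A\ast\g{w'}$, so $C\ast\g{w'}$ is a corank one free factor contained in $\bar A'$, hence equal to it. We may thus assume that $k\ge2$.

Choose $v,v'\in C$, nonsimple in $C$ and not proper powers, such that $v'$ is not conjugate to $v^{\pm1}$ and $a_1$ is not conjugate to a nontrivial power of either. Let $\mathcal V$ be the set of their $\bar A$-conjugates. Fix $\eta\in\partial C$ with trivial stabilizer in $F$.

We take for $h_n$ twists $x\mapsto u_nxu_n'$, with $u_n,u_n'\in B$. They act trivially on $A$. As $u_n$ and $u_n'$ vary, the projection of $h_nU'_{A'}$ to $L(B)$ coarsely covers a fiber. By $(\ddagger)$ and Proposition~\ref{fibered}, we can arrange that the projection of $(U_n')_{\bar A'}$ to $L(C)$ stays near $(T,v^np,v'^np)$, for some fixed $(T,p)$. Then $\tw_v(\eta,w\eta;U_n')$ and $\tw_{v'}(\eta,w^{-1}\eta;U_n')$ tend to infinity. By Lemma~\ref{linked}, $(U_n)$ and $(U_n')$ are $C$-linked. So all their twisting numbers about conjugates of $v$ and $v'$ agree up to bounded error.

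Say that $\xi\in\partial F$ \emph{escapes along} $c\in\mathcal V$ if $|\tw_c(\eta,\xi;U_n)|\to\infty$. The trees $(U_n)_{\bar A}$ are close to the fixed tree $\psi(U_A)$, which is far from $s_C$. So they are $C$-linked to a constant sequence, and no point of $\partial\bar A$ escapes. It follows that escaping is an $\bar A$-equivariant relation. Moreover, a point escapes along at most one $c$. Indeed, if its projection to one axis lies outside the projection of a second axis, then its projection to the second axis lies in the projection of the first.

As $U_n$ refines $\bar s$, the points $w\eta$ and $a_0t^{\epsilon_1}\eta$ have the same projection to $(U_n)_{\bar A}$. So $t^{\epsilon_1}\eta$ escapes along a conjugate of $v$. Likewise $t^{-\epsilon_k}\eta$ escapes along a conjugate of $v'$. Hence $\epsilon_1=\epsilon_k$, and $t\eta$ and $t^{-1}\eta$ escape along nonconjugate elements. Let $c$ be the element along which $t^{-\epsilon_1}\eta$ escapes. Then $a_1t^{\epsilon_2}\eta$ does not escape along $c$. This is clear if $\epsilon_2=\epsilon_1$. Otherwise $a_1\ne1$, and the point escapes along $a_1ca_1^{-1}\ne c$.

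Let $g=a_0t^{\epsilon_1}$. The points $g^{-1}\eta$ and $g^{-1}w\eta$ project to $(U_n)_{\bar A}$ as $t^{-\epsilon_1}\eta$ and $a_1t^{\epsilon_2}\eta$ do. So $\tw_{gcg^{-1}}(\eta,w\eta;U_n)$ is unbounded, and the same holds for $U_n'$. Choose $a\in\bar A$ with $c\in aCa^{-1}$. In $U_n'$, the axis of $gcg^{-1}$ lies in the subtree that collapses to the vertex of $\bar s'$ fixed by $ga\bar A'(ga)^{-1}$. If $ga\notin\bar A'$, all points of $\partial\bar A'$ have the same projection to this subtree. As $\eta,w\eta\in\partial\bar A'$, we conclude that $ga\in\bar A'$, and we take $w'=ga$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $q:X\to X'$ be a quasi-isometry as in Proposition~\ref{lift}. By Proposition~\ref{rose}, applied to $q$ and to a quasi-inverse, the permutation $s\mapsto\bar s$ is an automorphism of the rose-compatibility graph. By Theorem~\ref{hw}, it is induced by some $\gamma\in\Gamma$. So $q(s)$ is uniformly close to $\gamma s$ for all $s\in\Sp$. When $X'=X$, it follows that $q$ is at bounded distance from $\gamma$, since $\Sp$ is coarsely dense.

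Suppose now that $\gamma\in\Gamma$ is at bounded distance from the identity of $X$. It fixes $\partial X$ pointwise, so by Lemma~\ref{center} it moves the vertices of $\D$ a bounded distance in $\D$. By Proposition~\ref{relhyp} it preserves every link. Hence it fixes $\Sp$ pointwise, and $\gamma=1$.
\end{proof}

\section{Comparing the graphs}

The proof of Theorem~A allowed the source and the target to differ. This upgrades statements about the natural inclusions between our graphs to statements about arbitrary maps.

\begin{cor}\label{distinct}
For $N\ge19$, no two of the graphs $FS_N$, $FZ_N^{max}$ and $FZ_N$ are quasi-isometric.
\end{cor}

\begin{proof}
A quasi-isometry between two of them coarsely agrees on $\Sp$ with an element of $\Gamma$. So the inclusion of one graph in the other would be a quasi-isometry. Horbez showed that $FZ_N^{max}\to FZ_N$ is not one \cite{Hor16}. For the two other inclusions, take a surface of positive genus with fundamental group $F_N$, and a pseudo-Anosov homeomorphism of the complement of a nonseparating curve. It fixes a maximally-cyclic splitting. Its lamination is carried by no proper free factor, so it acts loxodromically on $FS_N$ \cite{HM19}.
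\end{proof}

\end{document}
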